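\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Perturbations of completely positive projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kitaev proved that an almost idempotent unital completely positive map on a matrix algebra factors approximately through a C$^*$-algebra, with errors independent of the dimension. We remove the assumption of finite dimension. The factorisation holds, with a linear error bound, on every injective C$^*$-algebra, and in particular for quantum channels on an arbitrary Hilbert space. The proof rests on a distance formula for algebras which are only approximately associative. As an application we solve the $\mathcal P_\lambda$ problem for $\lambda$ near $1$: every real or complex $\mathcal P_{1+\varepsilon}$ Banach space is almost isometric to a $\mathcal P_1$ space.
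\end{abstract}

\maketitle

\section{Introduction}

In \cite{CE}, Choi and Effros showed that the range of a unital completely positive projection on a C$^*$-algebra is again a C$^*$-algebra, the product being obtained by multiplying and then projecting. Kitaev \cite{Kitaev} studied what remains of this when the map $\Phi$ only satisfies $\|\Phi^2-\Phi\|_{\rm cb}\leq\eta$. To such a map on $\BB(\HH)$ he attached a space with a product which obeys the C$^*$-axioms up to errors of order $\eta$. When $\HH$ is finite dimensional, he proved that this space is close to a true C$^*$-algebra and that $\Phi$ factors approximately through that algebra, with constants independent of the dimension. His theorem has since been used to round approximate quantum cellular automata \cite{RWW}. Its proof finds projections by the Lefschetz--Hopf theorem and assembles matrix algebras from them in finitely many steps, so it leaves the infinite dimensional case open.

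We settle that case. Theorem \ref{Main} shows that if $\Phi$ acts on any injective C$^*$-algebra, then up to errors of order $\eta$ it is a composition of two unital completely positive maps passing through another injective C$^*$-algebra, and the reverse composition is the identity. For normal $\Phi$ the intermediate algebra is a von Neumann algebra and the two maps are normal (Theorem \ref{Normal}). This covers channels on an arbitrary Hilbert space and on the injective factors of types II and III. We do not use the finite dimensional theorem, so it receives a new proof.

The commutative case bears on a much older question. A Banach space is a $\mathcal P_\lambda$ space if it is the range of a projection of norm at most $\lambda$ from every space containing it. The $\mathcal P_1$ spaces are the spaces $C(K)$ with $K$ extremally disconnected \cite{Kelley,Hasumi}, and the $\mathcal P_\lambda$ problem asks whether each $\mathcal P_\lambda$ space is isomorphic to one of these; see \cite{ZippinSurvey}. For $\lambda$ near $1$, Zippin gave a positive answer in finite dimensions \cite{Zippin}. There is also a positive answer for $\lambda<2$ when the space is already known to be a space of continuous functions \cite{Amir,IS}. We know of no earlier answer for general infinite dimensional spaces. Theorem \ref{Banach} provides one for all $\lambda$ sufficiently close to $1$.

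The perturbation theory of operator algebras has advanced greatly this year, with solutions announced to the similarity problem, the Kadison--Ringrose problem and the Kadison--Kastler conjecture for von Neumann algebras \cite{OAI1,OAI2,OAI3}, and with work on Ulam stability \cite{AFT}. Those results begin with at least one exact algebra. Here none is given, and the difficulty is to produce one.

Our approach has a parallel in that of Christensen, Sinclair, Smith and White \cite{CSSW}. In their work structure is carried between close algebras by Arveson's distance formula and its relatives. They show that such an inequality survives a perturbation, at the cost of an error term which can be absorbed \cite[Lemma 4.3]{CSSW}, and they obtain estimates which hold over matrices of all sizes at once. We prove that an inequality of the same kind, two cohomological degrees higher and again uniform over matrices, holds for Kitaev's approximate algebra. Its exact counterpart is the vanishing theorem of Christensen, Effros and Sinclair \cite{CES}. The error term is then absorbed by an iteration of the type introduced by Johnson \cite{Johnson} and by Raeburn and Taylor \cite{RT}.

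Section \ref{Back} fixes conventions and gives two consequences of injectivity. Section \ref{Tech} constructs the approximate algebra and represents it on a Hilbert space. The distance formula and the main theorem are in Section \ref{Stab}. Normal maps are treated in Section \ref{Norm} and Banach spaces in Section \ref{Ban}. Some questions are collected in Section \ref{Ques}.

\section{Injectivity and the Distance Formula}\label{Back}

All C$^*$-algebras are unital, and ucp stands for unital completely positive. The letter $C$ denotes an absolute constant which may change from line to line.

If $\phi$ is a multilinear map on operator spaces and $x_1,\dots,x_n$ are matrices of compatible sizes, then $\phi(x_1,\dots,x_n)$ is formed by the rule for matrix multiplication. Until Section \ref{Ban}, $\|\phi\|$ means the completely bounded norm, which is the supremum of $\|\phi(x_1,\dots,x_n)\|$ over all contractive matrices. Likewise, estimates involving elements of an operator space are asserted for matrices of every size. We write $O(t)$ for a term of norm at most $Ct$ when the variables are contractions.

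A C$^*$-algebra $A\subseteq\BB(\HH)$ is \emph{injective} if it is the range of a ucp projection on $\BB(\HH)$. Completely bounded maps into $A$ then extend with the same norm. The other standard facts that we need are listed below; see \cite{Paulsen} and \cite[Chapter 9]{ER}. We write $\otimes_h$ for the Haagerup tensor product and $\odot$ for the matrix product with entries in a tensor product.

\begin{proposition}\label{Facts}
\begin{itemize}
\item[\rm(i)] If $V$ is a subspace of a C$^*$-algebra $A$ and $\theta:V\to\BB(\HH,\KK)$ is completely bounded, then there is a completely positive contraction $\psi:A\to\BB(\HH)$ with $\theta(x)^*\theta(x)\leq\|\theta\|^2\psi(x^*x)$.
\item[\rm(ii)] A completely contractive multilinear map into $\BB(\HH,\KK)$ is a product $\theta_1(x_1)\cdots\theta_n(x_n)$ of linear complete contractions into spaces of Hilbert space operators.
\item[\rm(iii)] The completely bounded $n$-linear maps $V^n\to\BB(\HH)$ form the dual of $\overline{\HH}_r\otimes_hV\otimes_h\dots\otimes_hV\otimes_h\HH_c$, under the pairing
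\[
\langle\phi,\omega^*\odot x_1\odot\dots\odot x_n\odot\xi\rangle=\langle\phi(x_1,\dots,x_n)\xi,\omega\rangle .
\]
\item[\rm(iv)] A self-adjoint completely bounded map $\theta$ from a C$^*$-algebra into an injective C$^*$-algebra is a difference $\theta_+-\theta_-$ of completely positive maps with $\|\theta_++\theta_-\|\leq\|\theta\|$.
\item[\rm(v)] {\rm(Hamana \cite{Hamana})} Each C$^*$-algebra $B\subseteq\BB(\HH)$ lies in an operator system $I$ which is the range of a ucp projection on $\BB(\HH)$, and such that the only ucp map $I\to I$ fixing $B$ pointwise is the identity.
\end{itemize}
\end{proposition}

Arveson's distance formula \cite{Arveson}, in the form recorded in \cite[(2.1)]{CSSW}, states that for a C$^*$-algebra $B\subseteq\BB(\HH)$,
\begin{equation}\label{Arv}
d(t,B')=\tfrac12\|\mathrm{ad}(t)|_B\|,\qquad t\in\BB(\HH).
\end{equation}
We use it in the second of the following lemmas, which will let us replace almost contractive maps by ucp maps.

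\begin{lemma}\label{Positive}
Let $\theta:A\to B$ be a self-adjoint map between C$^*$-algebras, with $B$ injective. Suppose that $\|\theta\|\leq1+\delta$ and $\|\theta(1)-1\|\leq\delta\leq1/4$. Then there is a ucp map $\theta':A\to B$ with $\|\theta-\theta'\|\leq C\delta$. If $\theta$ is a normal map between von Neumann algebras, then $\theta'$ can be taken normal.
\end{lemma}

\begin{proof}
Take $\theta_\pm$ from Proposition \ref{Facts}(iv), and in the normal case replace them by their normal parts. Since $\theta_+(1)+\theta_-(1)\leq1+\delta$ and $\theta_+(1)-\theta_-(1)\geq1-\delta$, we have $\|\theta_-\|\leq\delta$ and $\|\theta_+(1)-1\|\leq2\delta$. Put $\theta'=\theta_+(1)^{-1/2}\theta_+(\cdot)\theta_+(1)^{-1/2}$.
\end{proof}

\begin{lemma}\label{Injective}
There is $\delta>0$ such that a C$^*$-algebra $B\subseteq\BB(\HH)$ is injective whenever it is the range of a projection $Q$ on $\BB(\HH)$ with $\|Q\|\leq1+\delta$.
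\end{lemma}

\begin{proof}
By averaging $Q$ with $t\mapsto Q(t^*)^*$ we may suppose that $Q$ is self-adjoint. Lemma \ref{Positive} gives a ucp map $\Psi$ on $\BB(\HH)$ within $C\delta$ of $Q$. Let $\Psi=W^*\pi(\cdot)W$ be a Stinespring dilation. For contractions $b$ over $B$,
\[
\|\pi(b)W-Wb\|^2=\|\Psi(b^*b)-\Psi(b)^*b-b^*\Psi(b)+b^*b\|\leq C\delta .
\]
Apply \eqref{Arv} to the direct sum of $\pi|_B$ and the identity representation, with $W$ as an off-diagonal operator. This gives an operator within $C\sqrt\delta$ of $W$ which intertwines the two representations. Its polar part $W_1$ is an isometry with the same two properties. So $\Psi_1=W_1^*\pi(\cdot)W_1$ is ucp, fixes $B$, and lies within $C\sqrt\delta$ of $Q$.

Let $I$ be as in Proposition \ref{Facts}(v), with projection $F$. Then $F\Psi_1$ is the identity on $I$, while $FQ=Q$. The idempotent $(\id-Q)|_I$ therefore has norm at most $C\sqrt\delta$. For small $\delta$ it vanishes, and $B=I$.
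\end{proof}

\section{Technical Preliminaries}\label{Tech}

Fix a C$^*$-algebra $A\subseteq\BB(\HH)$ and a ucp map $\Phi:A\to A$ with $\|\Phi^2-\Phi\|\leq\eta$, where $\eta$ is smaller than a suitable absolute constant. Following \cite{Kitaev}, use the binomial series to define
\[
P=\tfrac12\Big(\id+(2\Phi-\id)\big(\id+4(\Phi^2-\Phi)\big)^{-1/2}\Big).
\]
This is a unital self-adjoint idempotent which commutes with $\Phi$ and satisfies $\|P-\Phi\|\leq C\eta$. It is normal when $\Phi$ is. Its range $V$ is a closed operator system on which $\Phi$ is within $C\eta$ of the identity. Put
\[
x\star y=P(xy),\qquad x,y\in V.
\]
This product has unit $1$ and satisfies $(x\star y)^*=y^*\star x^*$. The Schwarz inequality $\Phi(x^*x)\geq\Phi(x)^*\Phi(x)$ gives
\begin{equation}\label{Cstar}
\|x\star y\|\leq(1+C\eta)\|x\|\|y\|,\qquad\|x^*\star x\|\geq(1-C\eta)\|x\|^2 .
\end{equation}

For $a\in A$ write $|a|=\|\Phi(a^*a)\|^{1/2}$. Part (ii) of the next lemma is due to Kitaev. We include a proof, which also yields the other two parts.

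\begin{lemma}\label{Approx}
For contractions $x,y,z$ over $V$ and $a$ over $A$, the following hold.
\begin{itemize}
\item[\rm(i)] $\Phi(x\Phi(a))=\Phi(xa)+O(\sqrt\eta)$ and $\Phi(\Phi(a)x)=\Phi(ax)+O(\sqrt\eta)$.
\item[\rm(ii)] $(x\star y)\star z=x\star(y\star z)+O(\eta)$.
\item[\rm(iii)] $|xy-x\star y|\leq C\eta^{1/4}$ and $|(xy-x\star y)z|\leq C\eta^{1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
The amplifications of $\Phi$ satisfy the same hypothesis, so it suffices to treat single elements. Let $\Phi=W^*\pi(\cdot)W$ be a Stinespring dilation. For $S,T$ in the span of $\pi(A)WA$ we have $S^*T\in A$. The formula $|T|=\|\Phi(T^*T)\|^{1/2}$ thus defines a seminorm on this span, and $\|\Phi(S^*T)\|\leq|S||T|$. Put $R(a)=(1-WW^*)\pi(a)W$, so that
\begin{equation}\label{Defect}
\Phi(a^*b)-\Phi(a)^*\Phi(b)=R(a)^*R(b).
\end{equation}
Applying $\Phi$ to this with $a=b=x$ gives $|R(x)|\leq C\sqrt\eta$. Applying $\Phi$ to it with the pair $(x^*,a)$ now gives the first statement of (i), and the second follows by taking adjoints.

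We claim that, for $T$ in $A$ or in the span above,
\begin{equation}\label{Right}
|Tx|\leq|T|+C\sqrt\eta\,\|T\| .
\end{equation}
Let $h=(T^*T)^{1/2}$. Then $\Phi(x^*h^2x)=S^*S$, where
\[
S=\pi(hx)W=\pi(h)W\Phi(x)+\pi(h)R(x).
\]
Since $\|\pi(h)W\|=|T|$, we have $|S|\leq|T|+C\sqrt\eta\|T\|$. Also $|Tx|^2\leq|S|^2+\eta\|T\|^2$, and \eqref{Right} follows.

The identity $R(yz)=R(y)\Phi(z)+(1-WW^*)\pi(y)R(z)$ and \eqref{Right} show that $|R(yz)|\leq C\sqrt\eta$. By \eqref{Defect},
\[
x\star(y\star z)=\Phi^2(xyz)-\Phi\big(R(x^*)^*R(yz)\big)+O(\eta)=\Phi(xyz)+O(\eta).
\]
Taking adjoints gives the same formula for $(x\star y)\star z$, which proves (ii).

Finally let $d=xy-x\star y$, so that $\Phi(d)=O(\eta)$. By (i), both $\Phi((x\star y)^*d)$ and $\Phi(x^*d)$ are $O(\sqrt\eta)$, and hence so is $\Phi(y^*x^*d)$. Thus $|d|^2\leq C\sqrt\eta$, and \eqref{Right} completes the proof of (iii).
\end{proof}

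The inclusion of $V$ in $\BB(\HH)$ is usually far from multiplicative, so we need a different representation.

\begin{definition}\label{Rep}
Let $V$ be an operator system with a bilinear product $x\cdot y$, not assumed associative. A \emph{$\delta$-representation} consists of a ucp map $j:V\to\BB(\KK)$ and a linear map $\rho:\BB(\KK)\to V$ with $\|\rho\|\leq2$, such that the four maps
\[
\rho j(x)-x,\quad j(x\cdot y)-j(x)j(y),\quad\rho(j(x)t)-x\cdot\rho(t),\quad\rho(tj(x))-\rho(t)\cdot x
\]
have norm at most $\delta$.
\end{definition}

The usual GNS construction fails here, because the errors in Lemma \ref{Approx} are small relative to operator norms and not relative to the norms of GNS vectors. We enlarge the inner product by a geometric series until it dominates its own errors. A similar device appears in Haagerup's work on cyclic representations \cite{Haagerup}.

\begin{lemma}\label{GNS}
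For each $\delta>0$ there is $\eta_1>0$ such that, if $A$ is injective and $\eta\leq\eta_1$, then $(V,\star)$ has a $\delta$-representation.
\end{lemma}

\begin{proof}
Put $D_1(x,u)=xu-x\star u$ and $D_2(x,y,u)=(xy-x\star y)u$. We write either map as $D(f,u)$, where $f$ stands for the earlier variables, taken to be contractions. By Lemma \ref{Approx}(iii), $|D(f,u)|\leq\tau\|u\|$ with $\tau=C\eta^{1/4}<1/2$.

We construct completely positive contractions $\psi_k:A\to\BB(\HH)$, with $\psi_0$ the inclusion, such that for both choices of $D$,
\begin{equation}\label{Dom}
\psi_k\Phi\big(D(f,u)^*D(f,u)\big)\leq8\tau^2\,\psi_{k+1}\Phi(u^*u).
\end{equation}
Given $\psi_k$, dilate $\psi_k\Phi$ as $W_k^*\pi_k(\cdot)W_k$. The multilinear map $\pi_k(D(f,u))W_k$ has norm at most $\tau$. By Proposition \ref{Facts}(ii) it has the form $\theta_1(f)\theta_2(u)$ with $\|\theta_1\|\leq\tau$ and $\|\theta_2\|\leq1$. As $\Phi|_V$ is invertible with inverse of norm at most $2$, we can write $\theta_2=\theta_3\Phi$ with $\|\theta_3\|\leq2$. Proposition \ref{Facts}(i) gives a completely positive contraction $\psi'$ with
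\[
\theta_2(u)^*\theta_2(u)\leq4\psi'\big(\Phi(u)^*\Phi(u)\big)\leq4\psi'\Phi(u^*u).
\]
The average of the maps $\psi'$ arising from $D_1$ and $D_2$ serves as $\psi_{k+1}$.

Let $\psi=\sum_{k\geq0}\tau^k\psi_k\Phi$. Then $\|\psi-\Phi\|\leq2\tau$, and summing \eqref{Dom} gives $\psi(D(f,u)^*D(f,u))\leq8\tau\psi(u^*u)$. For a Stinespring dilation $\psi=W^*\pi(\cdot)W$ this reads
\begin{equation}\label{Rel}
\|\pi(D(f,u))W\xi\|\leq\sqrt{8\tau}\,\|\pi(u)W\xi\|
\end{equation}
for all matrices $u$ over $V$ and columns $\xi$ over $\HH$. Let $\KK$ be the closed span of $\pi(V)W\HH$, let $Q$ be the projection onto it, and define a ucp map on $A$ by $j(a)=Q\pi(a)|_\KK$. The vectors $\pi(u)W\xi$ are dense in each $\KK^n$, so \eqref{Rel} gives
\[
\|(1-Q)\pi(x)Q\|\leq\sqrt{8\tau},\qquad\|\pi(xy-x\star y)Q\|\leq\sqrt{8\tau}
\]
for contractions $x,y$ over $V$. Write $\approx$ for equality up to a map whose norm tends to zero with $\eta$, uniformly in $A$ and $\Phi$. We have shown that $j(x)j(y)\approx j(x\star y)$.

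The polar part $w$ of $W$ is an isometry of $\HH$ into $\KK$, and $w^*j(a)w\approx\Phi(a)$. Let $E$ be a ucp projection of $\BB(\HH)$ onto $A$, and put $\rho(t)=PE(w^*tw)$. Then $\|\rho\|\leq2$ and $\rho j\approx\id$ on $V$. The map $\Theta(t)=j\Phi E(w^*tw)$ is ucp on $\BB(\KK)$ and $\Theta\approx j\rho$. For $m=j(x)$ with $x$ over $V$, it follows that $\Theta(m)\approx m$ and
\[
\Theta(m^*m)\approx\Theta j(x^*\star x)\approx j(x^*\star x)\approx m^*m .
\]
The Cauchy--Schwarz inequality for $\Theta$, which is a consequence of the identity \eqref{Defect} for this map, gives
\[
\|\Theta(tm)-\Theta(t)\Theta(m)\|\leq\|t\|\,\|\Theta(m^*m)-\Theta(m)^*\Theta(m)\|^{1/2}.
\]
Hence $j\rho(tj(x))\approx j(\rho(t))j(x)\approx j(\rho(t)\star x)$. Applying $\rho$ gives $\rho(tj(x))\approx\rho(t)\star x$, and the remaining condition follows by taking adjoints.
\end{proof}

\section{Stability of the Choi--Effros theorem}\label{Stab}

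Let $V$ carry a product with a $\delta$-representation. For bilinear $b$ and trilinear $a$ with values in $V$, define
\begin{align*}
\partial b(x,y,z)&=x\cdot b(y,z)-b(x\cdot y,z)+b(x,y\cdot z)-b(x,y)\cdot z,\\
\partial a(x,y,z,w)&=x\cdot a(y,z,w)-a(x\cdot y,z,w)+a(x,y\cdot z,w)\\
&\qquad-a(x,y,z\cdot w)+a(x,y,z)\cdot w .
\end{align*}
For maps into $\BB(\KK)$ we use the same formulae, with the outer variables acting through $j$. The following lemma is our substitute for \eqref{Arv}.

\begin{lemma}\label{Distance}
For each $\gamma>0$ there is $\delta>0$ with the following property. If $V$ has a $\delta$-representation and $a:V^3\to V$ is completely bounded with $\partial a=0$, then there is a bilinear map $b:V^2\to V$ with
\[
\|b\|\leq12\|a\|,\qquad\|a-\partial b\|\leq\gamma\|a\| .
\]
\end{lemma}

Before the proof, we explain why no averaging is needed. For an exact amenable algebra one finds $b$ by averaging over a group of unitaries, but errors would accumulate in the long products which this involves. Instead we use duality to reduce to a single triple of matrices and a single pair of vectors. All linear relations among these data are recorded by one scalar projection. They can then be preserved using one polynomial, whose degree does not depend on the size of the matrices.

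\begin{proof}[Proof of Lemma \ref{Distance}]
We may assume that $\|a\|=1$ and $\delta\leq1/3$. Then $\|x\|\leq3\|j(x)\|$, so the product has norm at most $4$ and $1\cdot x=x+O(\delta)$. Put $c=j\circ a$, so that $\|c\|\leq1$ and $\|\partial c\|\leq2\delta$.

Let $T_2$ and $T_3$ be the tensor products of Proposition \ref{Facts}(iii), formed with $\KK$ and with two and three copies of $V$. The map $\partial$ on bilinear maps into $\BB(\KK)$ is the adjoint of a map $\partial_*:T_3\to T_2$ of norm at most $C$. Given $\gamma'>0$, we shall prove that for small enough $\delta$,
\begin{equation}\label{Dual}
|\langle c,\zeta\rangle|\leq6\|\partial_*\zeta\|+\gamma'\|\zeta\|
\end{equation}
for all algebraic tensors $\zeta\in T_3$. This suffices. Indeed, apply the Hahn--Banach theorem to the subspace $\{(6\partial_*\zeta,\gamma'\zeta)\}$ of $T_2\oplus_1T_3$. It gives $\tilde b:V^2\to\BB(\KK)$ with $\|\tilde b\|\leq6$ and $\|c-\partial\tilde b\|\leq\gamma'$. By Definition \ref{Rep}, $b=\rho\circ\tilde b$ has $\|b\|\leq12$ and $\|a-\partial b\|\leq2\gamma'+C\delta$.

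Suppose then that $\|\zeta\|<1$, and write $\zeta=\omega^*\odot x\odot y\odot z\odot\xi$. Here $x,y,z$ are contractions in $\mathbb M_m(V)$, and $\xi,\omega\in\KK^m$ have norm at most $1$. Let $Y=\overline{\KK}_r\otimes_hV\otimes_hV$. We have $\partial_*\zeta=u\odot\xi-v\odot j(z)\xi$, where $u$ and $v$ are the rows over $Y$ given by
\begin{align*}
u&=(j(x)^*\omega)^*\odot y\odot z-\omega^*\odot(x\cdot y)\odot z+\omega^*\odot x\odot(y\cdot z),\\
v&=\omega^*\odot x\odot y .
\end{align*}
Fix $r$ with $\|\partial_*\zeta\|<r\leq\|\partial_*\zeta\|+1$. By the definition of the Haagerup norm, we can also write $\partial_*\zeta=w\odot\xi'$, where $w$ is a row over $Y$ with $\|w\|\leq r$, and $\xi'\in\KK^l$ has norm at most $1$. The row $g=(u,-v,-w)$ has norm at most $C$, and
\[
g\odot\theta=0,\qquad\text{where}\quad\theta=\begin{pmatrix}\xi\\ j(z)\xi\\ \xi'\end{pmatrix}\in\KK^{2m+l}.
\]
Let $p\in\mathbb M_{2m+l}$ be the orthogonal projection onto the space of vectors $(\langle\theta_i,\chi\rangle)_i$, with $\chi\in\KK$. Then $p\theta=\theta$ and $gp=0$.

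Define
\[
s=\frac1{\sqrt2}(1-p)\begin{pmatrix}1&0\\ z&0\\ 0&1\end{pmatrix},\qquad\xi_0=\begin{pmatrix}\xi\\ \xi'\end{pmatrix}.
\]
The matrix $s$ is a contraction over $V$, and $j(s)\xi_0=0$. Fix $n\in\mathbb N$, and let $e\in\mathbb M_{m+l}(V)$ be the $n$-th power of $1-s^*\cdot s$, with any fixed bracketing. Then
\[
\big\|j(e)-(1-j(s)^*j(s))^n\big\|\leq C_n\delta,
\]
where $C_n$ depends only on $n$. Since $t(1-t^2)^n\leq n^{-1/2}$ on $[0,1]$, for $\delta$ small in terms of $n$ we obtain
\begin{equation}\label{Excise}
\|e\|\leq4,\qquad\|j(e)\xi_0-\xi_0\|\leq Cn^{-1/2},\qquad\|s\cdot e\|\leq Cn^{-1/2}.
\end{equation}
We also require $\delta\leq n^{-1/2}$. Let $e_1$ consist of the first $m$ rows of $e$, and $e_2$ of the remaining rows. The last inequality in \eqref{Excise} shows that
\[
\|(1-p)f\|\leq Cn^{-1/2},\qquad\text{where}\quad f=\begin{pmatrix}e_1\\ z\cdot e_1\\ e_2\end{pmatrix}.
\]

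For a row $g'$ over $Y$ and a matrix $f'$ over $V$ of compatible sizes, put $G(g',f')=\langle c,g'\odot f'\odot\xi_0\rangle$. Then $|G(g',f')|\leq\sqrt2\|g'\|\|f'\|$. As $gp=0$, we have $G(g,f)=G(g,(1-p)f)$, and so
\begin{equation}\label{Upper}
|G(u,e_1)-G(v,z\cdot e_1)|\leq|G(w,e_2)|+Cn^{-1/2}\leq6r+Cn^{-1/2}.
\end{equation}
On the other hand, the definition of $\partial c$ gives
\[
G(u,e_1)-G(v,z\cdot e_1)=\langle\partial c(x,y,z,e_1)\xi_0,\omega\rangle-\langle c(x,y,z)j(e_1)\xi_0,\omega\rangle .
\]
The first term on the right is $O(\delta)$. By \eqref{Excise}, $j(e_1)\xi_0$ is within $Cn^{-1/2}$ of $\xi$. Together with \eqref{Upper}, this gives $|\langle c,\zeta\rangle|\leq6r+Cn^{-1/2}$. Choosing $n$ with $Cn^{-1/2}\leq\gamma'$, and then $\delta$, we obtain \eqref{Dual} by homogeneity.
\end{proof}

We return to the space $(V,\star)$ of Section \ref{Tech}. By a \emph{model} for $V$ we mean a C$^*$-algebra $B$ and a self-adjoint linear bijection $\kappa:B\to V$ such that
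\begin{equation}\label{Model}
\|\kappa\|,\ \|\kappa^{-1}\|\leq1+C\eta,\quad\kappa(1)=1+O(\eta),\quad\kappa(xy)=\kappa(x)\star\kappa(y)+O(\eta).
\end{equation}

\begin{proposition}\label{Exists}
If $A$ is injective and $\eta$ is sufficiently small, then $V$ has a model.
\end{proposition}

\begin{proof}
Take $\delta$ from Lemma \ref{Distance} for $\gamma=1/4$, and a $(\delta/2)$-representation of $(V,\star)$ from Lemma \ref{GNS}. This is a $\delta$-representation for every product within $\delta/4$ of $\star$.

Consider such a product which also satisfies $(x\cdot y)^*=y^*\cdot x^*$, and let
\[
a(x,y,z)=(x\cdot y)\cdot z-x\cdot(y\cdot z).
\]
On expanding $\partial a$, its ten terms cancel in pairs, so Lemma \ref{Distance} supplies a map $b$. We have $a(z^*,y^*,x^*)^*=-a(x,y,z)$. Consequently the map $b(y^*,x^*)^*$ satisfies the same two estimates as $b$, and after averaging we may assume that it equals $b(x,y)$. The new product $x\cdot y+b(x,y)$ again respects the involution. Its associator is
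\[
a(x,y,z)-\partial b(x,y,z)+b(b(x,y),z)-b(x,b(y,z)),
\]
which has norm at most $\|a\|/4+288\|a\|^2$. For small $\|a\|$ this is at most $\|a\|/2$.

Start this process at $\star$, whose associator is $O(\eta)$ by Lemma \ref{Approx}. The corrections have total norm at most $C\eta$, so for small $\eta$ the process can be continued indefinitely. It converges to an associative product $\circ$ which respects the involution and lies within $C\eta$ of $\star$. In particular $\circ$ satisfies \eqref{Cstar}, with a larger constant.

The map $x\mapsto1\circ x$ is within $C\eta$ of the identity, so there is $e=1+O(\eta)$ with $1\circ e=1$. Cancelling in $1\circ(e\circ x)=1\circ x$ shows that $e$ is a left unit. Then $e^*$ is a right unit, so $e$ is a unit.

After rescaling its norm, each $(\mathbb M_n(V),\circ)$ is a Banach $^*$-algebra. Let $h$ be a self-adjoint element. Repeated squaring and \eqref{Cstar} show that its spectral radius $r(h)$ lies between $(1-C\eta)\|h\|$ and $(1+C\eta)\|h\|$. For real $t$, the element $\exp(ith)$ is unitary, so its norm is bounded independently of $t$ by \eqref{Cstar}. Hence $h$ has real spectrum. By Pt\'ak's theorem \cite[\S41]{BD}, $r(x^*\circ x)^{1/2}$ is a C$^*$-seminorm on any Banach $^*$-algebra with this property. Here it agrees with $\|x\|$ up to a factor $1\pm C\eta$.

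Let $B$ be $(V,\circ)$ with this norm. By uniqueness of C$^*$-norms, the norm just found on $\mathbb M_n(V)$ is that of $\mathbb M_n(B)$. The identity map $\kappa:B\to V$ therefore satisfies \eqref{Model}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{Main}
There are absolute constants $\eta_0,C>0$ with the following property. Let $A$ be an injective C$^*$-algebra, for example $\BB(\HH)$ for any Hilbert space $\HH$. Let $\Phi:A\to A$ be a ucp map with $\|\Phi^2-\Phi\|_{\rm cb}\leq\eta\leq\eta_0$. Then there are an injective C$^*$-algebra $B$ and ucp maps $\Delta:B\to A$ and $\Upsilon:A\to B$ such that
\[
\|\Delta\Upsilon-\Phi\|_{\rm cb}\leq C\eta,\qquad\|\Upsilon\Delta-\id_B\|_{\rm cb}\leq C\eta,
\]
and, for all $n$ and all $x,y\in\mathbb M_n(B)$,
\[
\|\Upsilon(\Delta(x)\Delta(y))-xy\|\leq C\eta\|x\|\|y\| .
\]
\end{theorem}

\begin{proof}
Let $(B,\kappa)$ be any model for $V$, and represent $B$ faithfully on a Hilbert space $\KK$. Since $A$ is injective, $\kappa$ extends to $\tilde\kappa:\BB(\KK)\to A$ with the same norm. Then $\kappa^{-1}P\tilde\kappa$ is a projection onto $B$ of norm at most $1+C\eta$, so $B$ is injective by Lemma \ref{Injective}. Lemma \ref{Positive} now gives ucp maps $\Delta=\kappa+O(\eta)$ and $\Upsilon=\kappa^{-1}P+O(\eta)$. The three estimates follow from \eqref{Model} and $P=\Phi+O(\eta)$.
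\end{proof}

Choi and Effros used their theorem to identify the injective operator systems. That conclusion is stable too.

\begin{corollary}\label{Systems}
Suppose that an operator system $S\subseteq\BB(\HH)$ is the range of a projection $Q$ with $\|Q\|_{\rm cb}\leq1+\varepsilon$, where $\varepsilon$ is sufficiently small. Then there is a ucp bijection from $S$ onto an injective C$^*$-algebra whose inverse has completely bounded norm at most $1+C\varepsilon$.
\end{corollary}

\begin{proof}
We may take $Q$ self-adjoint. Lemma \ref{Positive} gives a ucp map $\Phi=Q+O(\varepsilon)$, to which Theorem \ref{Main} applies with $\eta=C\varepsilon$. Both compositions of $\Upsilon|_S$ and $Q\Delta$ are within $C\varepsilon$ of the identity, so $\Upsilon|_S$ is the required map.
\end{proof}

\section{Normal maps}\label{Norm}

A quantum channel is the preadjoint of a normal ucp map, so for channels we need the factorisation to be normal. The corrections in Proposition \ref{Exists} come from the Hahn--Banach theorem and need not be weak$^*$-continuous. We recover continuity afterwards by passing to a summand of the bidual.

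\begin{theorem}\label{Normal}
In Theorem \ref{Main}, suppose that $A$ is an injective von Neumann algebra and that $\Phi$ is normal. After adjusting the absolute constants, $B$ can be taken to be a von Neumann algebra and $\Delta$, $\Upsilon$ to be normal.
\end{theorem}

\begin{proof}
The projection $P$ is now normal, so $V$ is weak$^*$-closed. It suffices to find a model in which the algebra is a von Neumann algebra and $\kappa$ is weak$^*$-continuous. Then $\kappa^{-1}$ is also weak$^*$-continuous, and the normal case of Lemma \ref{Positive} can be used in the proof of Theorem \ref{Main}.

Let $B=(V,\circ)$ be the model from Proposition \ref{Exists}. Identify $B^{**}$, as a vector space, with the range $V^{**}$ of $P^{**}$ in $A^{**}$. The two families of matrix norms agree up to a factor $1\pm C\eta$. Extend $\star$ to $V^{**}$ by $x\star y=P^{**}(xy)$. This product and that of $B^{**}$ are separately weak$^*$-continuous, so they still differ by $O(\eta)$.

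Let $q:A^{**}\to A$ be the normal extension of the identity. Its kernel is $(1-z_0)A^{**}$ for a central projection $z_0$. Let $\iota:A\to z_0A^{**}$ be the inverse of its restriction to the complementary summand. Normality of $P$ gives $qP^{**}=Pq$. Hence $q$ maps $V^{**}$ onto $V$ and preserves $\star$.

The map $\sigma=P^{**}\iota:V\to V^{**}$ satisfies $q\sigma=\id$, and $\sigma q(x)=P^{**}(z_0x)$ for $x\in V^{**}$. Put $h=\sigma(1)=P^{**}(z_0)$, a self-adjoint element. Lemma \ref{Approx}(i), applied to $\Phi^{**}$, gives
\[
\sigma q(x)=h\circ x+O(\sqrt\eta)=x\circ h+O(\sqrt\eta).
\]
Taking $x=h$ shows that $h\circ h=h+O(\sqrt\eta)$. Since $h$ almost commutes with every unitary in $B^{**}$, Dixmier's approximation theorem puts it within $C\sqrt\eta$ of the centre. It is therefore within $C\sqrt\eta$ of a central projection $z\in B^{**}$, and
\begin{equation}\label{Central}
\sigma q(x)=z\circ x+O(\sqrt\eta).
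\end{equation}

Let $N$ be the von Neumann algebra $z\circ B^{**}$, and let $\kappa=q|_N:N\to V$. This map is self-adjoint and weak$^*$-continuous, has norm at most $1+C\eta$, and satisfies the last condition of \eqref{Model}. By \eqref{Central}, both of its compositions with $v\mapsto z\circ\sigma(v)$ are within $C\sqrt\eta$ of the identity. So $\kappa$ is bijective, and $c=\|\kappa^{-1}\|^{-1}\geq1/2$.

For a matrix $x$ over $N$ of norm one,
\[
c\leq\|\kappa(x^*x)\|\leq(1+C\eta)\|\kappa(x)\|^2+C\eta .
\]
Taking the infimum over $x$ gives $c\leq(1+C\eta)c^2+C\eta$. As $c\geq1/2$, this forces $c\geq1-C\eta$. Finally, putting $x=z$ and $y=\kappa^{-1}(1)$ in the last condition of \eqref{Model} gives $\kappa(z)=1+O(\eta)$. Thus $(N,\kappa)$ is a model.
\end{proof}

\section{Banach spaces with small projection constant}\label{Ban}

In this section norms of maps are the ordinary ones. A projection onto a $\mathcal P_{1+\varepsilon}$ space need not be close to a positive map, and the space has no distinguished unit. We apply Theorem \ref{Main} to the modulus of the projection, and use the resulting algebra to construct a unit.

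\begin{theorem}\label{Banach}
There are absolute constants $\varepsilon_0,C>0$ with the following property. If $0<\varepsilon\leq\varepsilon_0$ and $X$ is a nonzero real or complex $\mathcal P_{1+\varepsilon}$ space, then there are an extremally disconnected compact space $K$ and an isomorphism $S$ of $X$ onto $C(K)$, over the same scalars, with
\[
\|S\|\,\|S^{-1}\|\leq1+C\varepsilon^{1/4}.
\]
\end{theorem}

\begin{proof}
Let $\Gamma$ be the unit sphere of $X^*$, and regard $X$ as a subspace of $\ell^\infty(\Gamma)$. Let $P$ be a projection onto $X$ of norm at most $1+\varepsilon$, and write $X_1$ for the unit ball of $X$. For $g\in\Gamma$ we have
\[
P(a)(g)=\int_{\beta\Gamma}a\,\phi_g\,dm_g ,
\]
where $\phi_g$ is a Borel function of modulus one and $m_g$ is a positive measure with $1\leq\|m_g\|\leq1+\varepsilon$. Define $\Phi(a)(g)=\|m_g\|^{-1}\int a\,dm_g$. This is a ucp map on the complex algebra $\ell^\infty(\Gamma)$. From here on $|a|$ denotes the pointwise modulus, and inequalities between functions are pointwise. We have
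\begin{equation}\label{Mod}
|P(a)|\leq(1+\varepsilon)\Phi(|a|).
\end{equation}

Let $x\in X_1$ and $\|a\|\leq1$. Since $P(x)=x$, \eqref{Mod} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Peak}
\Phi(1-|x|^2)\leq1-|x|^2+2\varepsilon .
\end{equation}
Expanding the square shows that $\int|x\phi_g-x(g)|^2\,dm_g\leq1-|x(g)|^2+2\varepsilon$. Therefore
\begin{equation}\label{Point}
|P(xa)-x\Phi(a)|\leq C(1-|x|^2+\varepsilon)^{1/2}.
\end{equation}
Apply $\Phi$ and Jensen's inequality to this. Using \eqref{Mod} and $P^2=P$, we obtain
\begin{equation}\label{Mean}
\begin{split}
|P(xa)-P(x\Phi(a))|&\leq2\Phi\big(|P(xa)-x\Phi(a)|\big)\\
&\leq C\big(\Phi(1-|x|^2)+\varepsilon\big)^{1/2}.
\end{split}
\end{equation}

Given $g\in\Gamma$, choose $x\in X_1$ with $x(g)\geq1-\varepsilon$. By \eqref{Peak}--\eqref{Mean}, consecutive terms in the list
\[
\Phi(a)(g),\qquad P(xa)(g),\qquad P(x\Phi(a))(g),\qquad\Phi^2(a)(g)
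\]
differ by at most $C\sqrt\varepsilon$. In the real case we use this for the real and imaginary parts of $a$. Thus $\|\Phi^2-\Phi\|\leq\eta$ with $\eta=C\sqrt\varepsilon$. The same bound holds for the completely bounded norm, since the range is commutative.

The algebra $\ell^\infty(\Gamma)$ is injective, so Theorem \ref{Main} provides $B$, $\Delta$ and $\Upsilon$. Note that $\Upsilon\Phi=\Upsilon+O(\eta)$. By the last estimate of that theorem, commutators of contractions in $B$ have norm at most $C\eta$. A noncommutative C$^*$-algebra contains an element $b$ of norm one with $b^2=0$, and then $\|b^*b-bb^*\|=1$. So $B$ is commutative. Being injective, it is $C(K)$ for an extremally disconnected $K$.

Next we find $u\in X_1$ with
\begin{equation}\label{Unit}
\Phi(1-|u|^2)\leq C\eta .
\end{equation}
For $t>0$ and $x\in X_1$, let $U_x$ be the open subset of $K$ on which $\Upsilon(1-|x|^2)<t$. Suppose that a nonempty clopen set $L$ misses every $U_x$. Since $\|\Delta(\chi_L)\|\geq1-C\eta$, there is $g\in\Gamma$ with $\Delta(\chi_L)(g)\geq1/2$. Choose $x\in X_1$ with $x(g)\geq1-\varepsilon$. Then \eqref{Peak} gives
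\[
t/2\leq\Delta\Upsilon(1-|x|^2)(g)\leq C\eta .
\]
Taking $t$ to be a sufficiently large absolute multiple of $\eta$, we conclude that the sets $U_x$ have dense union. By maximality there are disjoint clopen sets $K_i\subseteq U_{x_i}$ whose union is dense.

Put $f_i=\Delta(\chi_{K_i})$. These functions are positive and $\sum_if_i\leq1$. Hence $w=\sum_if_ix_i$ converges pointwise on $\Gamma$, with $\|w\|\leq1$ and $|w-x_i|\leq2(1-f_i)$. Let $u=P(w)/(1+\varepsilon)$. By \eqref{Mod},
\[
|u-x_i|\leq C\Phi(1-f_i)+\varepsilon .
\]
Now $\Upsilon\Phi(1-f_i)=1-\chi_{K_i}+O(\eta)$. So on $K_i$ we have $\Upsilon(|u-x_i|)\leq C\eta$, and hence $\Upsilon(1-|u|^2)\leq C\eta$. The constant does not depend on $i$, so by continuity this holds on all of $K$. Applying $\Delta$ gives \eqref{Unit}.

Define
\[
S(x)=\Upsilon(\bar ux),\quad x\in X,\qquad\qquad T(f)=P(u\Delta(f)),\quad f\in C(K).
\]
Positive maps preserve real functions, so these make sense over either field. They satisfy $\|S\|\leq1$ and $\|T\|\leq1+\varepsilon$. Write $\approx$ for equality up to $O(\sqrt\eta)$. Using \eqref{Mod}, \eqref{Unit}, and \eqref{Mean} with $u$ in place of $x$, we find
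\begin{align*}
TS(x)&\approx P(u\Phi(\bar ux))\approx P(|u|^2x)\approx x,\\
ST(f)&\approx\Upsilon\Phi\big(\bar uP(u\Delta f)\big)\approx\Upsilon\Phi\big(|u|^2\Phi\Delta f\big)\approx\Upsilon\Phi^2\Delta f\approx f .
\end{align*}
For small $\varepsilon$ it follows that $S$ is invertible, and $\|S^{-1}\|\leq1+C\sqrt\eta\leq1+C\varepsilon^{1/4}$.
\end{proof}

\section{Questions}\label{Ques}

Theorem \ref{Banach} says nothing about the $\mathcal P_\lambda$ problem for large $\lambda$. Within the perturbative range, three hypotheses that we have used invite further study. The first is injectivity, which supplied the map $\rho$ of Lemma \ref{GNS}.

\begin{question}
Does an almost idempotent normal ucp map on an arbitrary von Neumann algebra factor approximately through a von Neumann algebra?
\end{question}

Kitaev's finite dimensional rigidity theorem also holds for approximate algebras which carry no matrix norms, while our argument uses these norms throughout. The factorisations of bounded length in \cite[Section 2]{CSSW} suggest one way to introduce them.

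\begin{question}
Is an approximate C$^*$-algebra in the sense of \cite{Kitaev}, with a predual but without given matrix norms, always close to a von Neumann algebra?
\end{question}

Finally, Corollary \ref{Systems} needs a unit, and we have removed this requirement only for Banach spaces.

\begin{question}
Is every $(1+\varepsilon)$-injective operator space, for small $\varepsilon$, almost completely isometric to an injective one?
\end{question}

\end{document}
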